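\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{mthm}{Main Theorem}
\newtheorem{keylemma}{Key Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}

\title{Every ribbon fusion category is a vertex tensor category}
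\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every ribbon fusion category over $\CC$, with no unitarity or nondegeneracy assumption, is ribbon equivalent to a vertex tensor category of modules for a simple self-contragredient vertex operator algebra of CFT type. The central charge can be any real number $c>1$. Consequently, a vertex operator algebra can be glued to a partner along any of its ribbon fusion categories of modules, and every spherical fusion category arises from a vertex operator algebra extension. The proof rests on a vanishing theorem for the bundles that the category defines on $\Mbar_{0,n}$, with a bound independent of $n$. Since their monodromy need not be unitary, we control its growth by the renormalized volume of quasi-Fuchsian $3$-manifolds.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

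Creutzig, Kanade and McRae \cite{CKM} proved that two vertex operator algebras can be glued along semisimple ribbon categories of modules exactly when these categories are braid-reversed equivalent. This leaves two existence questions. Which categories occur? And does a given vertex operator algebra have a partner to which it can be glued? We answer both for fusion categories. The fusion categories in the examples of \cite{CKM} come from affine vertex algebras and $W$-algebras at admissible levels and are usually not unitary, so we make no positivity assumption.

We first state a theorem about the category alone, and then its consequences for vertex operator algebras.

\subsection{Tensor category results}

Let $\cC$ be a ribbon fusion category. Label $n\geq4$ points by simple objects, and give them conformal weights $w_a$ compatible with the twists. The possible correlation functions are sections of a flat bundle whose monodromy comes from the braiding. If we require that each cluster $S$ of colliding points produce only weights at least $t_S$, we get a vector bundle $\cE(t)$ on the moduli space $\Mbar_{0,n}$. Put
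\[
L(t)=\sum_a w_a\psi_a-\sum_S t_SD_S,
\]
where the $\psi_a$ are the cotangent classes and the $D_S$ are the boundary divisors, and let $\kappa$ be the log canonical class. Precise definitions are in Section \ref{sec:local}.

\begin{mthm}\label{mthm:vanishing}
There is a constant $\mu$, depending only on $\cC$, such that
\[
H^q(\Mbar_{0,n},\cE(t))=0\qquad(q>0)
\]
whenever $L(t)-\mu\kappa$ is nef.
\end{mthm}

The point is that $\mu$ does not depend on $n$, although the ranks of the bundles may grow exponentially. For unitary $\cC$ this follows from Kodaira--Nakano vanishing. In general the monodromy is unbounded, and we use the following estimate instead. Here $\rho_g$ is the Turaev--Viro representation of the genus $g$ mapping class group, and $V_R(X',X)$ is the renormalized volume of the quasi-Fuchsian manifold with conformal boundary $X'\sqcup\overline X$.

\begin{keylemma}\label{key}
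There is a constant $C$, depending only on $\cC$, with the following property. For each $g\geq2$ and each point $X$ of Teichm\"uller space there is a constant $C'$ such that
\[
|\tr\rho_g(h^{\pm1})|\leq C'\exp\big(C\,V_R(hX,X)\big)
\]
for all mapping classes $h$.
\end{keylemma}

Renormalized volume is a K\"ahler potential for the Weil--Petersson form, whose class is a multiple of $\kappa$. So a fixed power of $\kappa$ compensates for the growth of the monodromy.

\subsection{Applications to vertex operator algebras}

Our modules are ordinary: they are graded by $L_0$-eigenvalues that are bounded below, with finite-dimensional weight spaces.

\begin{mthm}\label{mthm:voa}
Let $\cC$ be a ribbon fusion category over $\CC$ with simple objects $X_i$, $i\in I$, where $X_0=\one$. Let $c>1$ be real and let $N$ be a sufficiently large integer. Then there are a simple self-contragredient vertex operator algebra $V$ of CFT type and central charge $c$, and inequivalent simple $V$-modules $W_i$ with $W_0=V$, such that:
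\begin{enumerate}
\item The category $\cV$ of finite direct sums of the $W_i$ is closed under contragredients and admits the vertex tensor category structure of \cite{HLZ}.
\item There is a ribbon equivalence $\cC\to\cV$ sending $X_i$ to $W_i$, where the twist on $\cV$ is $e^{2\pi\sqrt{-1}L_0}$.
\item In weights at most $N$, the algebra $V$ agrees with its Virasoro subalgebra and the other $W_i$ vanish.
\end{enumerate}
\end{mthm}

In particular, the space of \emph{all} intertwining operators of type $\binom{W_k}{W_i\,W_j}$ is $\Hom_\cC(X_i\otimes X_j,X_k)$. Together with \cite{CKM}, this supplies gluing partners.

\begin{cor}\label{cor:glue}
Let $U$ be a simple self-contragredient vertex operator algebra of CFT type. Let $\cU$ be a vertex tensor category of $U$-modules that is closed under contragredients and is a ribbon fusion category, with simple objects $U_i$. Then there are $V$ and $W_i$ as in Main Theorem \ref{mthm:voa} such that
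\[
A=\bigoplus_i U_i'\otimes W_i
\]
is a simple self-contragredient vertex operator algebra of CFT type in which $U$ and $V$ are mutual commutants.
\end{cor}

\begin{cor}\label{cor:defect}
For every spherical fusion category $\cF$ over $\CC$, there are $V$ and $\cV$ as in Main Theorem \ref{mthm:voa} and a simple CFT-type extension $V\subseteq A$ in $\cV$, such that the tensor category of not necessarily local $A$-modules in $\cV$ is equivalent to $\cF$.
\end{cor}

Main Theorem \ref{mthm:voa} solves the reconstruction problem in the form where rationality is not required. The usual reconstruction conjecture asks for a rational, $C_2$-cofinite algebra whose entire module category is a given modular category. We do not prove that conjecture. We make no claim that $V$ is rational, $C_2$-cofinite or unitary, or that $\cV$ contains all $V$-modules.

Previous realizations concern particular families. These include twisted doubles of finite groups \cite{EG}, the Haagerup center (see \cite{Hu,DJX}), certain Haagerup--Izumi centers \cite{ER}, and categories of type $\mathfrak{sl}_N$ \cite{CGY}. Realizations of reversed categories are studied in \cite{DLRW}. A statement for all ribbon fusion categories cannot demand strong rationality and the full module category, even in the modular case: by \cite{Obs}, some non-unitary modular category is not ribbon equivalent to the module category of any strongly rational vertex operator algebra.

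Several of our tools have precedents. Vertex algebras were built from systems of correlation functions by Gaberdiel and Goddard \cite{GG}. The work closest to our construction is that of Roitman \cite{Ro}, who embedded a given commutative algebra in a Griess algebra by dividing a universal vertex algebra by the radical of an invariant form; he left the finite-dimensionality of the weight spaces as a conjecture. Bounding Turaev--Viro invariants by simplicial volume through drilling is an idea of Detcherry and Kalfagianni \cite{DK}, who treated $SU(2)$ at large level. The use of $L^2$ sections and Poincar\'e series on universal covers follows the circle of ideas in \cite{Ko}.

\subsection{Examples}

The theorem covers the centers of the Asaeda--Haagerup and extended Haagerup categories, all their Galois conjugates, and the obstructed category of \cite{Obs}. Corollary \ref{cor:glue} applies to the full module category of every strongly rational vertex operator algebra, including the non-unitary minimal models and rational $W$-algebras. It also applies to the categories of ordinary modules at admissible level used in \cite{CKM}.

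\subsection{Outlook}

Logarithmic conformal field theory suggests the same question for non-semisimple finite ribbon categories. Our proof of Main Theorem \ref{mthm:vanishing} uses that twists have finite order and that $SL(2,\ZZ)$ acts through a finite group. Both can fail without semisimplicity, and we leave that case open.

\section{Local systems from ribbon fusion categories}\label{sec:local}

In this section we define the bundles $\cE(t)$ and record some nef divisors.

\subsection{Covariant sections}

Write $X_{i^*}=X_i^*$. The $X_i$ have nonzero dimensions, and their twists $\theta_i$ are roots of unity \cite{EGNO}. Fix an integer $\ell\geq4$ and numbers $h_i\in\frac1\ell\ZZ$ with $\theta_i=e^{2\pi\sqrt{-1}h_i}$.

Give distinct points $z_1,\dots,z_n\in\CC$ \textbf{labels} $i_a\in I$ and \textbf{weights} $w_a\in h_{i_a}+\ZZ$. The braiding makes $\Hom(X_i,X_{i_1}\otimes\cdots\otimes X_{i_n})$ the fibre, at $z_1>\dots>z_n$, of a permutation-equivariant local system $\LL^i$ on configuration space. We choose orientations so that for $n=2$, the components of a single-valued section are multiplied by $\theta_i/\theta_{i_1}\theta_{i_2}$ when $z_1$ circles $z_2$ counterclockwise.

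Suppose the points of a subset $S$ lie in a disc containing no others. Then $\LL^i$ is a direct sum over \textbf{channels} $j\in I$. The $j$th summand is $\LL^j$ for $S$, tensored with $\LL^i$ for the configuration in which $S$ is replaced by one point with label $j$. These are the usual properties of the genus zero modular functor of $\cC$ \cite[Chapter 5]{BK}. Putting $z_a=z+\epsilon\xi_a$ for $a\in S$, a holomorphic section has a Laurent expansion
\begin{equation}\label{eq:cluster}
\varphi=\sum_{j\in I}\ \sum_{d\in h_j+\ZZ}\epsilon^{d-w(S)}\varphi_{j,d},\qquad w(S)=\sum_{a\in S}w_a.
\end{equation}
We say that $\varphi$ has \textbf{order at least $t$ along $S$} if $\varphi_{j,d}=0$ for $d<t$.

A holomorphic section of $\LL^0$ is \textbf{covariant} if it is killed by the operators
\begin{equation}\label{eq:witt}
\sum_a\big(z_a^{k+1}\partial_a+(k+1)w_az_a^k\big)
\end{equation}
for $k=-1,0,1$. Equivalently, $\varphi\prod_a(dz_a)^{w_a}$ is M\"obius invariant.

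Let $n\geq4$. Fixing three points at $\infty,0,1$ identifies covariant sections with holomorphic sections of a local system $\LL$ on $M_{0,n}$. Its local monodromies have orders dividing $\ell$. The boundary divisors of $\Mbar_{0,n}$ are $D_S=D_{S^c}$, $2\leq|S|\leq n-2$; sums over $S$ count each divisor once. The order of $\varphi$ along $S$, or along $S^c$, is the order of vanishing of $\varphi\prod_a(dz_a)^{w_a}$ along $D_S$.

Given $t_S=t_{S^c}\in\frac1\ell\ZZ$, let $\cE(t)$ be the sheaf of sections having order at least $t_S$ along each $D_S$. Near a boundary point, $\LL$ is a sum of rank one systems. So $\cE(t)$ is locally free, with a basis of flat sections times fractional monomials in the equations of the boundary. Absorbing the divisor of $\prod_a(dz_a)^{w_a}$, we can describe $\cE(t)$ as the sheaf of sections of $\LL$ with poles of order at most $a_S$ along $D_S$, where
\begin{equation}\label{eq:aS}
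a_S\in\tfrac1\ell\ZZ,\qquad \sum_Sa_SD_S\equiv L(t).
\end{equation}

\subsection{Nef divisors}

Put $\delta=\sum_SD_S$ and $\psi=\sum_a\psi_a$. The class $\kappa=K+\delta=\psi-\delta$ is ample. We use the standard relations
\begin{equation}\label{eq:relations}
\kappa=\sum_S\frac{(|S|-1)(|S^c|-1)}{n-1}D_S,\qquad \psi_a=\sum_{a\in S,\ b,b'\notin S}D_S,
\end{equation}
where $a,b,b'$ are distinct. Let $H_s=1+\frac12+\dots+\frac1s$.

\begin{lemma}\label{lem:nef}
The following classes are nef.
\begin{enumerate}
\item $3\kappa-\sum_Se_SD_S$, where $0\leq e_S\leq1$.
\item $2\psi_a-\sum_{b\in J}D_{\{a,b\}}$, where $a\notin J$, and $|J|\leq2$ if $n=4$.
\item $\sum_au_{\{a\}}\psi_a-\sum_Su_SD_S$. Here the points have positive integer sizes, $s(S)$ is the total size of $S$, and
\[
u_S=H_{s(S)}+H_{s(S^c)}-H_{s(S)+s(S^c)}.
\]
\end{enumerate}
Moreover, $0\leq H_{\min(s(S),s(S^c))}-u_S<1$.
\end{lemma}

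\begin{proof}
For (1) and (2) we argue on strata, as in \cite{GKM}. An irreducible curve meets the interior of the smallest closed boundary stratum containing it, and this stratum is a product of spaces $\Mbar_{0,m}$. So it suffices to show that on each factor the class is a nonnegative combination of boundary divisors. The class $\kappa$ restricts to $\kappa$ on each factor. If $D_S$ contains the stratum, then $-D_S$ restricts to a sum of two cotangent classes, which is such a combination. The other $D_S$ restrict to zero or to distinct boundary divisors.

Now (1) follows because the coefficients of $\kappa$ in \eqref{eq:relations} are at least $\frac13$. For (2), consider the factor containing $a$. If $m\geq5$, add the expressions for $\psi_a$ given by two disjoint pairs $\{b,b'\}$; the sum contains every divisor that separates $a$ and one other point from the rest. If $m=4$, at most two points of $J$ lie on this factor, since for $n\geq5$ one of its special points is a node. So the degree is nonnegative.

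For (3), say that $S$ splits a set $R$ if both $S$ and $S^c$ meet $R$. The class
\[
\sum_{\{a\}\text{ splits }R}\psi_a-\sum_{S\text{ splits }R}D_S
\]
is zero for $|R|\leq3$ and is otherwise the pullback of $\kappa$ from $\Mbar_{0,R}$. So it is nef. Attach to each point $a$ the maximum $\xi_a$ of $s(\{a\})$ exponential random variables of mean one, all independent. Take $R=\{a:\xi_a>\tau\}$, integrate over $\tau>0$, and take expectations. The coefficient belonging to $S$ is the expectation of $\min(\max_S\xi,\max_{S^c}\xi)$. The maximum of $s$ such variables has mean $H_s$, so this expectation is $u_S$.

The last assertion follows from $H_{2s}-H_s<1$.
\end{proof}

\section{From hyperbolic volume to vanishing}\label{sec:vanishing}

Here we prove Key Lemma \ref{key} and Main Theorem \ref{mthm:vanishing}.

\subsection{Proof of Key Lemma \ref{key}}

Let $Z$ be the Turaev--Viro theory of $\cC$. It is isomorphic to the Reshetikhin--Turaev theory of the center $\cZ(\cC)$ \cite{TV}, and its representation of $SL(2,\ZZ)$ has finite image \cite{NS}. If $T_h$ is the mapping torus of $h$, then $\tr\rho_g(h)=Z(T_h)$. We write $\|T_h\|$ for simplicial volume, so that $\|T_h\|=\|T_{h^{-1}}\|$. Key Lemma \ref{key} is the combination of the next two lemmas.

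\begin{lemma}\label{lem:TV}
We have $|Z(T_h)|\leq C_g\exp(C\|T_h\|)$, where $C$ depends only on $\cC$, and $C_g$ depends only on $\cC$ and $g$.
\end{lemma}

\begin{proof}
If a closed oriented manifold has a possibly singular triangulation with $t$ tetrahedra, then the state sum shows that its invariant has absolute value at most $e^{O(t)}$. We claim that the same bound holds for a manifold glued along tori, by arbitrary maps, from triangulated pieces with $t$ tetrahedra in total.

First we standardize the tori. The $1$-skeleton of a triangulated torus contains a subdivided theta graph or figure eight whose complement is a disc. Two triangulations of a disc that agree on the boundary together bound a ball, which we may triangulate by coning. Use this once to replace the complementary disc by a cone. Then use it once around each arc of the graph to remove the subdivision vertices. This attaches collars with $O(t)$ tetrahedra in total, whose outer triangulations belong to a fixed finite list.

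Now the invariant depends on each gluing map only through a finite quotient of $SL(2,\ZZ)$. So, without changing the invariant, we may take the gluing maps from a fixed finite list, and triangulate their mapping cylinders once and for all. The resulting manifold has $O(t)$ tetrahedra. This proves the claim.

By the Nielsen--Thurston classification and hyperbolization, $T_h$ can be cut along incompressible tori into a number of pieces bounded in terms of $g$. Each piece is hyperbolic or belongs to a finite list depending on $g$. The sum of the hyperbolic volumes is a universal multiple of $\|T_h\|$ \cite{Gr,So}. By the J\o rgensen--Thurston theorem \cite{KR}, a hyperbolic $3$-manifold of volume $v$ is a Dehn filling of a manifold triangulated with $O(v)$ tetrahedra, the constant being universal. Apply the claim, counting the solid tori as pieces.
\end{proof}

Fix $X$ in the Teichm\"uller space $\cT_g$, and put $v=V_R(\,\cdot\,,X)$. We use three facts.
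\begin{enumerate}
\item[(V1)] The form $dd^cv$ is a positive multiple of the Weil--Petersson form, and the multiple is independent of $g$ \cite{TT,KS}.
\item[(V2)] The function $v$ is Lipschitz for the Weil--Petersson metric \cite{Sc}.
\item[(V3)] Each end of a quasi-Fuchsian manifold of genus $g$ is foliated by Epstein surfaces for $r\geq r_0$, with $r_0$ independent of the manifold. The metric there is
\[
dr^2+\tfrac12\,g_0\big((e^r+e^{-r}B)\,\cdot\,,(e^r+e^{-r}B)\,\cdot\,\big).
\]
Here $g_0$ is the hyperbolic metric at infinity, $B$ has constant trace, and the traceless part of $B$ is given by the Schwarzian derivative of the uniformizing map. For fixed $r$, the volume between the two surfaces differs from $V_R$ by an amount bounded in terms of $g$ and $r$ \cite{KS,BBB}.
\end{enumerate}

\begin{lemma}\label{lem:volume}
We have $\|T_h\|\leq C\,v(hX)+C_g$, where $C>0$ is universal.
\end{lemma}

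\begin{proof}
By the Kraus--Nehari inequality and Cauchy's estimates, $B$ and its derivatives have universal bounds with respect to $g_0$. Take $r_0$ large. On $r_0\leq r\leq r_0+1$, interpolate between the hyperbolic metric and the product metric $dr^2+e^{2r_0}g_0$. The resulting metric has universally bounded curvature. For the manifold with boundary $hX\sqcup\overline X$, the two product ends are isometric. Gluing them gives a metric on the mapping torus with universally bounded curvature, and its volume is at most $v(hX)$ plus a constant depending on $g$. By Gromov's inequality \cite{Gr}, under a fixed lower Ricci bound the simplicial volume is at most a fixed multiple of the volume.
\end{proof}

\subsection{A weight on the universal cover}

Let $\pi:Y\to\Mbar_{0,n}$ be the normalization in the field obtained by adjoining $\ell$th roots of all invertible regular functions on $M_{0,n}$. Near a boundary point, the boundary divisors have local equations $\epsilon_j$ that are cross-ratios, and every invertible function is a monomial in the $\epsilon_j$ times a local unit. So $Y$ is given locally by the $\epsilon_j^{1/\ell}$. Thus $Y$ is smooth and projective, and
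\begin{equation}\label{eq:KY}
K_Y\equiv\pi^*(\kappa-\delta/\ell).
\end{equation}
The pullback of $\LL$ extends to a local system $\EE$ on $Y$.

Let $\tY$ be the universal cover of $Y$, with deck group $G$. Each cross-ratio lifts to a map from $Y$ to the Fermat curve of degree $\ell$, and hence to a map from $\tY$ to the unit disc. Cross-ratios separate the points of $\Mbar_{0,n}$, so we obtain a bounded holomorphic map $\Phi:\tY\to\CC^r$ with discrete fibres.

Let $\sigma$ be an irreducible subquotient of the representation of $G$ defining $\EE$. Choose a relatively compact measurable fundamental domain in $\tY$. Define a function $R$ on $\tY$ to be $\max(1,\|\sigma(\gamma)^{-1}\|)$ on the translate by $\gamma$ of this domain. Let $\Theta$ be a smooth form representing $\pi^*\kappa$.

\begin{prop}\label{prop:weight}
There is $\mu_0>0$, depending only on $\cC$, for which $\tY$ carries a locally bounded function $u$ such that $\mu_0\Theta+dd^cu\geq0$ and $e^uR^2$ is bounded.
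\end{prop}

\begin{proof}
Put $g=n-1$. Doubling a sphere with $n$ holes, and extending by the identity, maps its pure mapping class group to the mapping class group of genus $g$. Since $\cC$ is a ribbon subcategory of $\cZ(\cC)$, factorization shows that the restriction of $\rho_g$ contains the monodromy representation of $\LL$, up to a unitary character. Let $P$ be the subgroup lying over $\pi_1(\pi^{-1}M_{0,n})$. Then $P$ surjects onto $G$, and up to a unitary character, $\sigma$ is an irreducible subquotient of $\rho_g|_P$.

The matrix coefficients of this subquotient vanish on the radical of the algebra spanned by $\rho_g(P)$. That radical is the kernel of the trace form. So the coefficients are linear combinations of finitely many functions $h\mapsto\tr\rho_g(h_j^{-1}h)$. By (V2), $v(hh_jX)-v(hX)$ is bounded in $h$. Hence Key Lemma \ref{key} gives
\begin{equation}\label{eq:growth}
\max(1,\|\sigma(h)^{-1}\|)\leq C'e^{Cv(hX)}\qquad(h\in P),
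\end{equation}
with $C>0$ depending only on $\cC$. Here we also used that $v(hX)$ is bounded below, by Lemma \ref{lem:volume}.

The Weil--Petersson completion of $\cT_g$ consists of marked stable curves \cite{Ma}, and $v$ extends to it by (V2). Gluing a fixed $n$-pointed sphere to a variable one gives an equivariant map $\iota$ from $\cT_{0,n}$ to this completion. It covers a map $\Mbar_{0,n}\to\Mbar_g$ under which the class $\kappa_1$ pulls back to $\kappa$.

By Wolpert \cite{W1,W2}, $\kappa_1$ has a continuous metric over $\Mbar_g$ whose curvature on $M_g$ is a universal multiple of the Weil--Petersson form. By (V1), there is a universal $a>0$ such that the local potentials of this metric minus $av$ are pluriharmonic on $\cT_g$. In plumbing coordinates, $\iota$ is a locally uniform limit of holomorphic maps into $\cT_g$, so this property passes to the limit. Thus there is a continuous function $p$ on $Y$ such that
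\[
\Theta+dd^c(p-a\,v\circ\iota)=0\quad\text{on }\cT_{0,n}.
\]

The space $\cT_{0,n}$ covers the complement of the boundary divisor in $\tY$. Let $u_0(y)$ be the supremum of $p-a\,v\circ\iota$ over the preimages of $y$. Sectors in coordinate polydiscs at the boundary have finite Weil--Petersson diameter \cite{Ma}. So our fundamental domain, with the boundary removed, is covered by a bounded set $\Omega\subset\cT_{0,n}$. By (V2), $v(\iota(hx))-v(hX)$ is bounded for $x\in\Omega$ and $h\in P$. It follows that $u_0$ is locally bounded below on $\tY$, and by \eqref{eq:growth} that $u_0+(a/C)\log R$ is bounded above.

Off the boundary, $u_0$ is locally the supremum of an equicontinuous family of $\Theta$-plurisubharmonic functions, so it is $\Theta$-plurisubharmonic. Being locally bounded, it extends across the boundary. Take $\mu_0=2C/a$ and $u=\mu_0u_0$.
\end{proof}

\subsection{Poincar\'e series}

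\begin{prop}\label{prop:poincare}
Let $A$ and $B$ be line bundles on $Y$ such that $A$ and $B-\mu_0\pi^*\kappa$ are ample. Then $H^q(Y,\EE\otimes K_Y^2\otimes B\otimes A)=0$ for $q>0$.
\end{prop}

\begin{proof}
Using a composition series, we may replace $\EE$ by the local system of $\sigma$. Norms without a displayed weight refer to smooth metrics pulled back from $Y$. We use the H\"ormander--Demailly theorem \cite{De}: on a complete K\"ahler manifold, if a line bundle $L$ has a possibly singular metric whose curvature dominates the K\"ahler form, then every $\bar\partial$-closed $L^2$ form of type $(0,q)$, $q>0$, with values in $K\otimes L$ is $\bar\partial$ of an $L^2$ form.

\emph{Step 1.} For each $y\in\tY$ we construct a holomorphic section $s$ of $K_Y\otimes B$ over $\tY$ with $s(y)\neq0$ and $\int|s|^2e^{-u}<\infty$. The function $\phi=\dim Y\cdot\log|\Phi-\Phi(y)|^2$ is plurisubharmonic and bounded above. It has an isolated pole at $y$, where $e^{-\phi}$ is not integrable. The weight $e^{-u-\phi}$ makes $B$ uniformly positive. Let $s_0$ be a smooth section supported near $y$ that is holomorphic and nonzero around $y$. Solve $\bar\partial s_1=\bar\partial s_0$ with this weight. Then $s_1(y)=0$, and we take $s=s_0-s_1$. By Proposition \ref{prop:weight}, $\int|s|^2R^2<\infty$. Also $s$ is bounded, by the mean value inequality.

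\emph{Step 2.} Choose finitely many such sections $s_j$ with no common zero on the closure of the fundamental domain. Let $|\gamma|$ be word length in $G$, and put
\[
e^{u'}=\sum_{\gamma\in G}\eta^{|\gamma|}\sum_j|\gamma^*s_j|^2.
\]
Translation by $\gamma$ changes $R$ by a factor at most exponential in $|\gamma|$. So for small $\eta>0$ the series converges uniformly, and
\begin{equation}\label{eq:L1}
\int_{\tY}e^{u'}R^2<\infty.
\end{equation}
The function $u'$ is continuous, and $u'\circ\gamma-u'$ is bounded for each $\gamma$. The weight $e^{-u'}$ makes $K_Y\otimes B$ semipositive, and hence makes $K_Y\otimes B\otimes A$ uniformly positive.

\emph{Step 3.} Consider $(0,q)$-forms on $\tY$ with values in $K_Y^2\otimes B\otimes A$. Let $\mathcal D^q$ consist of the smooth forms with compact support. Let $\mathcal B^q$ consist of the forms $\alpha$ such that $\alpha$ and $\bar\partial\alpha$ are $L^2$ for the weight $e^{-u'}$. Both are bounded complexes of $G$-modules, and $\mathcal B^\bullet$ has cohomology only in degree zero. By \eqref{eq:L1} and the Cauchy--Schwarz inequality, the Poincar\'e series
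\[
\alpha\longmapsto\sum_{\gamma\in G}\sigma(\gamma)^{-1}\gamma^*\alpha
\]
converges in $L^1$ on $Y$. It defines a $G$-invariant chain map from $\mathcal B^\bullet\otimes\sigma$ to the Dolbeault complex of currents on $Y$. Write $H^q$ for the group that we wish to show is zero. Taking group hyperhomology, we get maps
\[
\mathbb H_{-q}(G,\mathcal D^\bullet\otimes\sigma)\longrightarrow\mathbb H_{-q}(G,\mathcal B^\bullet\otimes\sigma)\longrightarrow H^q.
\]
A partition of unity makes each $\mathcal D^q\otimes\sigma$ a direct summand of an induced $G$-module. So it has no higher homology, and its coinvariants are the smooth forms on $Y$. Smooth forms and currents compute the same cohomology, so the composite is an isomorphism. But the middle term is $H_{-q}(G,H^0(\mathcal B^\bullet)\otimes\sigma)$, which is zero for $q>0$.
\end{proof}

\begin{proof}[Proof of Main Theorem \ref{mthm:vanishing}]
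By \eqref{eq:aS}, the divisor $D=\pi^*\sum_Sa_SD_S$ is integral, and $\cE(t)$ is the Galois-invariant summand of $\pi_*(\EE\otimes\cO(D))$. Take $A=\pi^*\kappa$ and $B=D-2K_Y-A$. By \eqref{eq:KY},
\[
B\equiv\pi^*\big(L(t)-(3+\tfrac2\ell)\kappa+\tfrac2\ell\psi\big).
\]
Since $\psi$ is nef, Proposition \ref{prop:poincare} applies when $L(t)-(\mu_0+4)\kappa$ is nef.
\end{proof}

\section{From vanishing to correlation functions}\label{sec:correlators}

Fix $c>1$ and an integer $N\geq\max(\mu+2,3)$. We construct correlation functions for an infinite set of primary fields. We arrange that in each weight, long products of fields reduce to short ones, which will make the weight spaces finite-dimensional. We also include fields whose purpose is to exclude unwanted intertwining operators.

\subsection{States}\label{sec:states}

A \textbf{letter} $x$ has a label $i_x\in I$, a weight $w_x\in h_{i_x}+\ZZ$ with $w_x>N$, a \textbf{size} $s(x)\in\ZZ_{>0}$, and a \textbf{charge} $\ch(x)\in\ZZ^6$. A \textbf{word} is a finite multiset of letters, and we write unions by juxtaposition. Weight, size and charge are additive.

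For a word $\alpha$, consider holomorphic sections of $\LL^i$ on configurations of its letters. Let $\cO(\alpha)_{i,d}$ consist of those that are symmetric in equal letters, homogeneous of degree $d-w(\alpha)$, and of order at least $0$ along every nonempty subset. Let $\Gamma(\alpha)_{i,d}$ be the translation-invariant subspace. Its elements correspond to covariant sections with one more point, at infinity, of label $i^*$ and weight $d$. So $\Gamma(\alpha)_{i,d}$ is finite-dimensional, by coherence of $\cE(0)$. Taylor expansion in the center of mass then shows that $\cO(\alpha)_{i,d}$ is finite-dimensional, and zero for $d<0$.

Let $\M^\circ(\alpha)$ be the graded dual of $\cO(\alpha)$. The transposes of \eqref{eq:witt} give an action of the $L_k$, $k\geq-1$. Let $\M(\alpha)$ be the induced Virasoro module of central charge $c$. Thus $\M(\emptyset)$ is the vacuum module, and for a letter $x$, $\M(x)$ is a Verma module, whose generator we also call $x$. Write $\M=\bigoplus_\alpha\M(\alpha)=\bigoplus_{i\in I}\M_i$, the second sum being over labels. We call elements of $\M$ \textbf{states}.

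As in \cite{BPZ}, a homogeneous functional $\varphi$ on $\M(\alpha)$ is the same as a sequence of homogeneous sections $\varphi_k$ of nonnegative orders, with $k$ insertions of the Virasoro field at points $u_1,\dots,u_k$. They are symmetric and rational in the $u_j$, and the polar part of $\varphi_k$ in $u_1$ is
\[
\sum_a\Big(\frac{w_a}{(u_1-z_a)^2}+\frac{\partial_a}{u_1-z_a}\Big)\varphi_{k-1}
+\sum_{j>1}\bigg[\Big(\frac{2}{(u_1-u_j)^2}+\frac{\partial_{u_j}}{u_1-u_j}\Big)\varphi_{k-1}+\frac{(c/2)\varphi_{k-2}}{(u_1-u_j)^4}\bigg].
\]
These conditions are local, and the operators in them do not lower orders.

Suppose $\alpha=\alpha_1\cdots\alpha_p$. Put the letters of each $\alpha_j$, together with some Virasoro insertions, in a cluster around a point $z_j$, and expand as in \eqref{eq:cluster} in each cluster. In each cluster, the coefficients again form a sequence of the kind just described. So we may evaluate them on states $m_j\in\M(\alpha_j)$. If $\varphi$ has label $i$, this gives a holomorphic section
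\[
\varphi\big(m_1(z_1),\dots,m_p(z_p)\big)
\]
of $\LL^i$, where the points carry the labels of the $m_j$. Taking coefficients in the convergent expansion \eqref{eq:cluster} gives the following properties.

\begin{enumerate}
\item[(P1)] The section is equivariant under permutations, and $L_{-1}$ acting on $m_j$ gives $\partial_{z_j}$. A vacuum insertion can be omitted, $\varphi(m(0))=\varphi(m)$, and inserting $\omega=L_{-2}\one$ is inserting the Virasoro field.
\item[(P2)] If $z_1,\dots,z_k$ are closer to $z$ than the other points are, then the section is the absolutely convergent sum
\[
\sum_m\varphi\big(m(z),m_{k+1}(z_{k+1}),\dots\big)\ m^*\big(m_1(z_1-z),\dots,m_k(z_k-z)\big).
\]
Here $m$ runs over a homogeneous basis of $\M(\alpha_1\cdots\alpha_k)$, and $m^*$ is the dual basis.
\end{enumerate}

Since $c>1$, the vacuum module and the Verma modules of positive real weight are simple. So the block decomposition of Virasoro modules gives
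\[
\M(\alpha)=\bigoplus_{d\in\frac1\ell\ZZ,\ d\geq N}\M(\alpha)^d.
\]
Here $\M(\alpha)^N$ is generated by the states of weight at most $N$. For $d>N$, $\M(\alpha)^d$ is a sum of Verma modules of lowest weight $d$. Its space $P(\alpha)_d$ of primary vectors is dual to $\Gamma(\alpha)_d=\bigoplus_i\Gamma(\alpha)_{i,d}$. We call $d$ the \textbf{type} of the summand $\M(\alpha)^d$.

Suppose we have chosen covariant sections $F_\gamma\in\Gamma(\gamma)_{0,0}$ for some words $\gamma$. They define a functional $F$ on these $\M(\gamma)$ that kills the images of the $L_k$, $k\leq1$. So the \textbf{correlators} $F(m_1(z_1),\dots,m_p(z_p))$ satisfy the Virasoro Ward identities on the sphere. We often omit the points $z_j$. Write $m\perp\beta$ if the two-point function $F(m,m')$ vanishes for all $m'\in\M(\beta)$. By (P2) and analytic continuation, $m$ then has zero correlator with any list of states whose words have union $\beta$.

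A two-point function satisfying the Ward identities corresponds to a Virasoro-invariant pairing. So distinct types are orthogonal, and on a type $d>N$ the function is determined by its values on primary vectors. We will also use:
\begin{enumerate}
\item[(P3)] Let $t>N$. If such a two-point function vanishes on $\M^\circ(\alpha)_{<t}\times\M^\circ(\beta)$, then it vanishes on all types $d<t$.
\end{enumerate}
Indeed, $\M^\circ(\alpha)_{<t}$ generates these types. The Ward identities turn each $L_{-k}$, $k\geq2$, into operators $L_j$, $j\geq-1$, at the other point. Among those, $L_{-1}$ is a derivative and the rest preserve $\M^\circ(\alpha)_{<t}$ and $\M^\circ(\beta)$.

\subsection{The letters}\label{sec:letters}

For $s\geq1$ put
\[
\tau(s)=N+\lceil H_s\rceil/\ell.
\]
Let $k(N)=0$, and for a type $d>N$ let $k(d)$ be the largest $s$ with $\tau(s)\leq d$. The function $k$ is strictly increasing. A word $\alpha$ is \textbf{small} for $d$ if $s(\alpha)\leq k(d)$, and \textbf{big} otherwise. So a nonempty word is big exactly when $d<\tau(s(\alpha))$.

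We begin with \textbf{basic letters}. For each $i\in I$ and $1\leq\nu\leq6$ there is one of label $i$, size $1$, weight in $(N,N+1]$, and charge the $\nu$th basis vector $\varepsilon_\nu$. A \textbf{triple} is a list $(x_1,x_2,x_3)$ of basic letters with charges $(\varepsilon_1,\varepsilon_2,\varepsilon_3)$ or $(\varepsilon_4,\varepsilon_5,\varepsilon_6)$. We denote its labels by $i_1,i_2,i_3$. A charge $\chi$ is \textbf{good} for a triple if $\chi=0$ or $\chi$ is not in the span of the $\ch(x_\nu)$. Each charge is good for at least one of the two triples with given labels.

Next, for each type $d>N$ in increasing order, we introduce finitely many letters of \textbf{level} $d$.

\subsubsection*{Dual letters}
Call a word \textbf{old} for $d$ if it is nonempty, is small for $d$, and consists of basic letters and letters of level less than $d$. For old $\alpha$, let $\Gamma^\tau(\alpha)_{i,d}\subseteq\Gamma(\alpha)_{i,d}$ consist of the sections of order at least $\tau(s(S))$ along each proper subset $S$ with $|S|\geq2$. For each element $\varphi$ of a basis of this space, introduce a letter $\lambda=\lambda(\alpha,\varphi)$ of label $i^*$, weight $d$, size $k(d)$ and charge $-\ch(\alpha)$.

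Let $\Lambda_d$ be the span of these letters, and let $P_d^{\mathrm{old}}$ be the sum of the $P(\alpha)_d$ over old $\alpha$. All letters introduced from now on have size greater than $k(d)$. So the primary vectors of type $d$ belonging to small words form the finite-dimensional space
\[
P_d=P_d^{\mathrm{old}}\oplus\Lambda_d.
\]
Fix a basis of $P_d$ homogeneous in label and charge.

\subsubsection*{Auxiliary letters}
Put $E=3N+7$. For a triple, let $d_2$ be the element of $h_{i_2}+\ZZ$ in $[E-1,E)$. Let $Q\subseteq\Lambda_{d_2}$ be spanned by the dual letters of label $i_2$ attached to the word $x_1x_3$. At each level $d\geq E$, and for each triple, we introduce two families of letters of label $0$ and size $k(d)+2$.

\begin{enumerate}
\item[(a)] Let $p$ be a basis vector of $P_d$ with label $i_1$ such that $\chi=\ch(p)+\ch(x_2x_3)$ is good. Put $d_1=d$, and let $d_3$ be the element of $h_{i_3}+\ZZ$ in $(d-1,d]$. Introduce a letter $a$ of weight $\sum_\nu(d_\nu-w_{x_\nu})$. Its \textbf{anchors} are $x_1,x_2,x_3$.
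\item[(b)] Let $q$ be a basis vector of $P_{d'}$, $d'\leq d$, with label $i_2$ such that $\chi=\ch(q)+\ch(x_1x_3)$ is good. Introduce a letter $b$ of weight $\lceil2d\rceil+2$. Its anchors are $x_1,x_2$.
\end{enumerate}

Both kinds have charge $\chi-\ch(x_1x_2x_3)$ and integer weight at least $2d+2$. Because $\chi$ is good, we have:
\begin{enumerate}
\item[(C)] A word consisting of an auxiliary letter and two or three of its anchors, with repetition allowed, has nonzero charge, except for $ax_1x_2x_3$ when $\chi=0$.
\end{enumerate}
We call the exceptions \textbf{critical words}. Every letter $x$ satisfies $w_x\geq\tau(s(x))$, and there are finitely many words of each size.

Finally we specify some operator products. The following pairs of a word and a type are called \textbf{special}. In each of them the word is big, and we prescribe a Virasoro homomorphism $r$ on the corresponding summand of $\M$:
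\[
\begin{array}{c|c|l}
\text{word}&\text{special types}&\text{value of $r$}\\ \hline
ax_1&\leq d_1&p\text{ on type }d_1,\text{ otherwise }0\\
ax_2&\leq d_2&q(a)\text{ on type }d_2,\text{ otherwise }0\\
ax_3&<d_3&0\\
bx_1&\leq d&0\\
bx_2&\leq d'&q\text{ on type }d',\text{ otherwise }0.
\end{array}
\]
The vector $q(a)\in Q$ will be chosen below, and it is zero if $\chi\neq0$. For these two-letter words, each relevant space $\Gamma$ is spanned by a power of the difference of the two positions. The entries $p$, $q(a)$ and $q$ are the values of $r$ on the dual primary vector.

\subsection{The recursion}

Let $\gamma$ have at least four letters, and number them. For a boundary divisor $D_S$, define $t_S\in\frac1\ell\ZZ$ by requiring that a type be less than $t_S$ exactly when $S$ and $S^c$ are both big for it, or one of them is special for it. So $t_S$ equals
\[
t^0_S=\tau\big(\min(s(S),s(S^c))\big)
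\]
unless $S$ or $S^c$ consists of an auxiliary letter and one of its anchors.

\begin{lemma}\label{lem:H1}
If $\gamma$ has charge zero and is not critical, then $H^1(\cE(t))=0$.
\end{lemma}

\begin{proof}
By Main Theorem \ref{mthm:vanishing}, it suffices to show that $L(t)-(N-2)\kappa$ is nef. In the notation of Lemma \ref{lem:nef}, $t^0_S=N+u_S/\ell+e_S$ with $0\leq e_S\leq2/\ell\leq\frac12$. For a letter $x$, put $U_x=N+u_{\{x\}}/\ell$, so that $U_x\leq\tau(s(x))\leq w_x$. Then $L(t)-(N-2)\kappa$ is the sum of
\[
2\kappa-\sum_Se_SD_S,\qquad \frac1\ell\Big(\sum_xu_{\{x\}}\psi_x-\sum_Su_SD_S\Big),\qquad\sum_x(w_x-U_x)\psi_x-\sum_S(t_S-t_S^0)D_S.
\]
The first two classes are nef by parts (1) and (3) of Lemma \ref{lem:nef}.

In the third, assign each positive coefficient $t_S-t^0_S$ to an auxiliary letter $y$ responsible for it. Say $S=\{y,x\}$ and $y$ has level $d$. Then $t_S\leq d+1/\ell$, and $t^0_S\geq U_y-1/\ell$ because $s(x)=1$. Hence
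\[
2(t_S-t_S^0)\leq2d+1-2U_y\leq w_y-U_y.
\]
So the terms belonging to $y$ form a nonnegative combination of the classes in Lemma \ref{lem:nef}(2). When $\gamma$ has four letters, the condition $|J|\leq2$ holds by (C). The remaining terms are nonnegative multiples of the nef classes $\psi_x$.
\end{proof}

\begin{thm}\label{thm:F}
There are covariant sections $F_\gamma\in\Gamma(\gamma)_{0,0}$ with $F_\emptyset=1$ and, whenever $\alpha$ is big for $d$, Virasoro homomorphisms
\[
r:\M(\alpha)^d\longrightarrow\bigoplus_{\beta\text{ small for }d}\M(\beta)^d
\]
preserving label and charge, such that:
\begin{enumerate}
\item $F_\gamma=0$ if $\ch(\gamma)\neq0$.
\item For $\lambda=\lambda(\alpha,\varphi)$ of level $d$, the section $F_{\lambda\alpha}$ is $\varphi$ when $\lambda$ is placed at infinity. Moreover $F_{\lambda\beta}=0$ for all other old $\beta$ with $s(\beta)\leq s(\alpha)$, and $F(\Lambda_d,\Lambda_d)=0$.
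\item $r$ has the prescribed values on special pairs, for suitable vectors $q(a)$.
\item $m-rm\perp\beta$ for all $m$ in the domain of $r$ and all words $\beta$.
\end{enumerate}
\end{thm}

\begin{proof}
At stage $n$ we first define $F$ on words of size $n$. Then we define $r$ on the non-special big pairs $(\alpha,d)$ with $s(\alpha)+k(d)=n$, and on the special pairs whose auxiliary letter has size $n$. The induction hypothesis after stage $n$ is that (4) holds whenever $r$ has been defined on $m\in\M(\alpha)^d$ and $s(\alpha\beta)\leq n$. The case $n=0$ is empty.

Suppose stage $n-1$ is complete, and let $s(\gamma)=n$. We must choose $F_\gamma$ so that
\begin{equation}\label{eq:R}
F(m,m')=F(rm,m')
\end{equation}
whenever $\gamma=\alpha\beta$, $m\in\M(\alpha)^d$, $m'\in\M(\beta)^d$, and $rm$ is already defined. The right side is known, since $r$ lowers size. In this situation, either $(\alpha,d)$ is special or $\alpha$ and $\beta$ are both big for $d$. If $rm'$ is also defined, then the induction hypothesis gives
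\begin{equation}\label{eq:twosided}
F(rm,m')=F(rm,rm')=F(m,rm').
\end{equation}
If $\ch(\gamma)\neq0$, then $F_\gamma=0$ satisfies \eqref{eq:R}. So assume $\ch(\gamma)=0$. Steps 1--3 treat the words not occurring in (2), and Step 4 treats those that do.

\smallskip
\emph{Step 1: non-critical words with at least four letters.} Condition \eqref{eq:R} concerns only boundary divisors $D_S$ and types less than $t_S$. Call $S$ \textbf{reducible} if $r$ is already defined on all these types of $\M(S)$. At least one of $S$ and $S^c$ is reducible, and $S$ is reducible whenever $|S^c|\geq3$. For reducible $S$, form the series
\[
J_S=\sum_mF\big((rm)(z),\,(x(z_x))_{x\in S^c}\big)\ m^*\big((x(z_x-z))_{x\in S}\big),
\]
where $m$ runs over a homogeneous basis of the types less than $t_S$ in $\M(S)$. This is a formal series in the scale of the cluster $S$. It is independent of $z$ and covariant, because $r$ and the projection onto these types commute with $L_{-1},L_0,L_1$.

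We claim that $J_S$ is a section of $\cE(0)$ on the formal neighborhood of $D_S$. Put two points of $S$ at $0,\epsilon$ and two points of $S^c$ at $1,\infty$. This gives a formal section along the interior of $D_S$, and by covariance it is independent of the choices. Its coefficients have nonnegative order along all subsets of $S$ and of $S^c$. So it is regular at the general point of each intersection of $D_S$ with another boundary divisor, and it extends over the rest of $D_S$ by Hartogs' theorem.

Next we check that these sections are compatible. Suppose $S$ and $S^c$ are both reducible. If $J_S$ and $J_{S^c}$ first differed in an order $d<t_S$, then on shrinking both clusters we would find states $m,m'$ of weight $d$ with $F(rm,m')\neq F(m,rm')$. This contradicts \eqref{eq:twosided}.

Two distinct divisors that meet can be written $D_S$ and $D_T$, where $\gamma=S\sqcup R\sqcup T$ with $R$ nonempty. Then $S$ and $T$ are both reducible. Expand in the two clusters $S$ and $T$. Let $m\in\M^\circ(S)$ and $m'\in\M^\circ(T)$ have weights less than $t_S$ and $t_T$ respectively. The corresponding coefficients of $J_S$ and $J_T$ are $F(rm,R,m')$ and $F(m,R,rm')$. By the induction hypothesis, both equal $F(rm,R,rm')$.

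Locally, the order conditions are given by powers of distinct coordinates in each rank one summand of $\cE(0)$. So this pairwise compatibility implies that the $J_S$ define a section of $\cE(0)/\cE(t)$. By Lemma \ref{lem:H1}, it lifts to a section of $\cE(0)$. Average the lift over permutations of equal letters to obtain $F_\gamma$. By (P3), \eqref{eq:R} holds for every reducible side of a divisor. By \eqref{eq:twosided}, it then holds for the other side wherever $r$ is defined.

\smallskip
\emph{Step 2: critical words.} Let $\gamma=ax_1x_2x_3$, and put $n_\nu=d_\nu-w_a-w_{x_\nu}$. These are integers with sum $-2w_a$. With $a$ at $\zeta$, set
\[
F_\gamma=\frac{\prod_\nu(\zeta-z_\nu)^{n_\nu}}{(z_1-z_2)^{n_2}(z_1-z_3)^{n_3}}\ F\big(p(z_1),x_2(z_2),x_3(z_3)\big).
\]
This section is covariant and has order at least $d_\nu$ along $ax_\nu$. Its leading coefficient at $\zeta=z_1$ is $F(p,x_2,x_3)$. Its leading coefficient at $\zeta=z_2$ is a covariant three-point section of weights $w_{x_1},d_2,w_{x_3}$. By (2), every such section is $F(x_1,q,x_3)$ for a unique $q\in Q$, and this is our choice of $q(a)$. The choice uses only words of size at most $k(d_1)+2=s(a)$, so it can indeed be made at stage $s(a)$. Now \eqref{eq:R} follows from (P3) and \eqref{eq:twosided}.

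\smallskip
\emph{Step 3: words with at most three letters.} A letter is small for its own type, and so is the empty word. So only special pairs impose conditions. For one or two letters, we take $F_\gamma=0$. A condition on three letters has $\gamma=yxx'$, where $y$ is auxiliary, $x$ is an anchor of $y$, and $w_{x'}$ is a special type for $yx$. It prescribes the constant in a covariant three-point section, which we are free to choose. By (C), $x'$ is not an anchor of $y$. The pair $x'x$ cannot impose a second condition, since that would need both $w_{x'}<w_y$ and $w_y<w_{x'}$. If there is no condition, we take $F_\gamma=0$.

\smallskip
\emph{Step 4: the words in (2).} Let $\gamma=\lambda\beta$, with $\beta$ old and $s(\beta)\leq s(\alpha)$. The auxiliary letters in $\beta$ have level less than $d$, so there is no condition if $\gamma$ has at most three letters. Otherwise each divisor is $D_S$ for some $S\subsetneq\beta$. Then $t_S=\tau(s(S))$ and $S$ is reducible. The series $J_S$ involves only words $\lambda\beta'$ with $\beta'$ old and $s(\beta')<s(\alpha)$, so $J_S=0$. Thus any section of $\cE(t)$ satisfies \eqref{eq:R}. In particular, we may take the value $0$ or $\varphi$ required by (2). There is no condition on a word of two dual letters.

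\smallskip
\emph{Step 5: the map $r$.} For newly defined special pairs there is nothing to check, since their words have size $n+1$. Let $(\alpha,d)$ be big and not special, with $s(\alpha)+k(d)=n$. We need $m-rm\perp\beta$ for all small $\beta$. If $d=N$, then $\beta=\emptyset$, and this condition defines $r$ because $\M(\emptyset)$ is simple and self-contragredient.

Let $d>N$. It suffices to find, for each $m\in P(\alpha)_d$, a vector $rm\in P_d$ with $F(m-rm,P_d)=0$. Any $y\in P(\alpha)_d\oplus P_d$ gives a functional $F(y,\cdot)$ on $P^{\mathrm{old}}_d$, that is, a family of sections $\varphi_\beta\in\Gamma(\beta)_d$ indexed by old words.

Suppose that $\varphi_{\beta'}=0$ for all old $\beta'$ with $s(\beta')<s(\beta)$. We claim that $\varphi_\beta\in\Gamma^\tau(\beta)_d$. Take $S\subsetneq\beta$ and a state $m'\in\M(S)$ of weight less than $\tau(s(S))$. Then $rm'$ was defined before stage $2k(d)$, and $2k(d)<n$. We have established (4) for this state in all words of size at most $n$. So
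\[
F(y,m',\beta\setminus S)=F(y,rm',\beta\setminus S).
\]
The right side pairs $y$ with old words of smaller size, so it vanishes. This proves the claim.

By (2), the letters of $\Lambda_d$ give linearly independent functionals on $P_d^{\mathrm{old}}$, whose terms of least size form bases of the spaces $\Gamma^\tau(\beta)_d$. Subtracting these letters in order of increasing size and applying the claim, we see that each $F(y,\cdot)$ agrees on $P^{\mathrm{old}}_d$ with $F(\lambda,\cdot)$ for some $\lambda\in\Lambda_d$.

Now use the linear independence to choose $m_0\in P_d^{\mathrm{old}}$ with $F(m-m_0,\Lambda_d)=0$. Then choose $\lambda\in\Lambda_d$ with $F(m-m_0-\lambda,P_d^{\mathrm{old}})=0$. Since $F(\Lambda_d,\Lambda_d)=0$, the vector $rm=m_0+\lambda$ has the required property. These choices can be made linearly in $m$, and separately for each label and charge. This completes stage $n$.
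\end{proof}

\section{From correlation functions to vertex operator algebras}

We now deduce Main Theorem \ref{mthm:voa} from Theorem \ref{thm:F}.

\subsection{The algebra and its modules}

Call $m\in\M$ \textbf{null} if $m\perp\beta$ for all $\beta$. The null states form a Virasoro submodule graded by label and charge. Let $W_i$ be the quotient of $\M_i$ by its null states, and put $V=W_0$.

By Theorem \ref{thm:F}(4), the type $N$ part of $\bigoplus_iW_i$ is the image of the Virasoro vacuum module, and this image is nonzero because $F_\emptyset=1$. For $d>N$, the primary vectors of type $d$ come from the finite-dimensional space $P_d$. So the $W_i$ have finite-dimensional weight spaces, and Main Theorem \ref{mthm:voa}(3) holds.

If a functional $\varphi$ vanishes on null states, then by (P2) its sections vanish as soon as one argument is null. So (P1) and (P2) hold for the $W_i$. For $f\in\Hom(X_i\otimes X_j,X_k)$, define $\mathcal Y_f$ by
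\[
\langle\varphi,\mathcal Y_f(m,z)m'\rangle=f\circ\varphi\big(m(z),m'(0)\big),\qquad \varphi\in W_k',\ m\in W_i,\ m'\in W_j.
\]
By (P2), we have absolutely convergent identities
\begin{equation}\label{eq:assoc}
\begin{aligned}
\langle\varphi,\mathcal Y_{f}(m_1,z_1)\mathcal Y_{f'}(m_2,z_2)m_3\rangle&=f\circ(1\otimes f')\circ\varphi\big(m_1(z_1),m_2(z_2),m_3(0)\big),\\
\langle\varphi,\mathcal Y_{f}(\mathcal Y_{f'}(m_1,z_1-z_2)m_2,z_2)m_3\rangle&=f\circ(f'\otimes1)\circ\varphi\big(m_1(z_1),m_2(z_2),m_3(0)\big)
\end{aligned}
\end{equation}
for $|z_1|>|z_2|>0$ and $|z_2|>|z_1-z_2|>0$ respectively. The same holds for longer products. All these functions continue analytically to configuration space with regular singularities.

There is no monodromy in the position of a state of label $0$, so the functions are rational in that variable. Thus \eqref{eq:assoc} and (P1) give rationality, commutativity and associativity, together with the vacuum and derivative properties. By \cite{FHL}, it follows that $V$ is a vertex operator algebra with conformal vector $\omega$, that the $W_i$ are $V$-modules, and that $\mathcal Y_f$ is an intertwining operator of type $\binom{W_k}{W_i\,W_j}$.

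The algebra $V$ has CFT type and no states of weight one, so $F$ defines an invariant form on $V$ \cite{Li}. The two-point function then gives an invariant pairing between $W_i$ and $W_{i^*}$. It is nondegenerate by the definition of null states. Hence $W_i'\cong W_{i^*}$.

\begin{lemma}\label{lem:simple}
Each $W_i$ is a simple $V$-module.
\end{lemma}

\begin{proof}
Each basic letter pairs nontrivially with a dual letter, so it is not null. In particular $W_i\neq0$. Let $w\in W_i$ be nonzero and homogeneous, and suppose that $y\in W_{i^*}$ is orthogonal to the submodule generated by $w$. We show that $y=0$.

Choose a homogeneous $w'\in W_{i^*}$ with $F(w',w)\neq0$, let $m\in W_i$, and consider $F(y,m,w',w)$. By (P2), its component in channel $0$ for the pair $(m,w')$ is a sum of terms $F(y,v,w)$ with $v\in V$. So this component vanishes identically.

Now let $w'$ approach $w$. The vacuum spans the states of weight zero, and all other weights are positive. So the leading term of the correlator is $F(y,m)F(w',w)$, in channel $0$ for the pair $(w',w)$. By rigidity, and because $\dim X_i\neq0$, this channel has nonzero component in channel $0$ for $(m,w')$. Therefore $F(y,m)=0$ for all $m$, and $y=0$.
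\end{proof}

\subsection{Fusion rules}

\begin{prop}\label{prop:fusion}
The map $f\mapsto\mathcal Y_f$ is an isomorphism from $\Hom(X_i\otimes X_j,X_k)$ onto the space of all intertwining operators of type $\binom{W_k}{W_i\,W_j}$.
\end{prop}

\begin{proof}
Put $(i_1,i_2,i_3)=(i,j,k^*)$, and fix distinct points $z_1,z_2,z_3$. Intertwining operators correspond to conformal blocks $B:W_{i_1}\otimes W_{i_2}\otimes W_{i_3}\to\CC$ at these points. Under this correspondence the $\mathcal Y_f$ become the blocks
\[
B_f=f\circ F(\,\cdot\,,\,\cdot\,,\,\cdot\,),\qquad f\in\Hom(X_{i_1}\otimes X_{i_2}\otimes X_{i_3},\one).
\]
For either triple with these labels, Theorem \ref{thm:F}(2) shows that $f\mapsto B_f(x_1,\cdot\,,x_3)|_Q$ is an isomorphism onto $Q^*$. This proves injectivity.

Vertex operators respect charge. So the restriction of a block to total charge $\chi$, extended by zero, is again a block. It therefore suffices to treat a block $B$ supported in one charge $\chi$. Choose a triple for which $\chi$ is good. If $\chi=0$, subtract a suitable $B_f$ to arrange
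\begin{equation}\label{eq:BQ}
B(x_1,Q,x_3)=0.
\end{equation}
If $\chi\neq0$, then \eqref{eq:BQ} holds automatically. We show that $B=0$.

For a primary vector $v\in V$ of weight $w$, the Ward identities give a rational function $G_v(\zeta)$. It has poles only at the $z_\nu$ and is $O(\zeta^{-2w})$ at infinity. Its Laurent series at $z_1$ is $\sum_nB(v_{(n)}x_1,x_2,x_3)(\zeta-z_1)^{-n-1}$, and similarly at $z_2$ and $z_3$.

First let $p$ be a basis vector of $P_d$, $d\geq E$, with label $i_1$ and charge $\chi-\ch(x_2x_3)$. Let $a$ be its auxiliary letter. By Theorem \ref{thm:F}(3) and (4), the series $Y(a,\zeta)x_\nu$ has no terms of weight less than $d_\nu$. Its coefficient of weight $d_\nu$ is $p$ for $\nu=1$ and $q(a)$ for $\nu=2$. So $G_a$ has order at least $n_\nu=d_\nu-w_a-w_{x_\nu}$ at $z_\nu$. Since $\sum_\nu n_\nu=-2w_a$, the function $G_a$ is a constant multiple of $\prod_\nu(\zeta-z_\nu)^{n_\nu}$. Its coefficient of order $n_2$ at $z_2$ is $B(x_1,q(a),x_3)=0$. Hence $G_a=0$, and $B(p,x_2,x_3)=0$. By the Virasoro Ward identities, $B(\cdot\,,x_2,x_3)$ vanishes on all types $d\geq E$.

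Next let $q$ be a basis vector of any $P_{d'}$, with label $i_2$ and charge $\chi-\ch(x_1x_3)$. Let $b$ be an auxiliary letter attached to $q$. Every $b_{(n)}x_1$ lies in types greater than $E$, so $G_b=0$. But $q$ is a coefficient of $Y(b,\zeta)x_2$, so $B(x_1,q,x_3)=0$. Thus $B(x_1,\cdot\,,x_3)$ vanishes on all types greater than $N$. It also vanishes on type $N$, which has charge zero, because the charge $\ch(x_1x_3)$ is not good. Therefore $B(x_1,W_{i_2},x_3)=0$.

Finally, for any $m_3$, the vectors $m_1$ with $B(m_1,W_{i_2},m_3)=0$ form a submodule. To see this, apply the Ward identity with a rational function that approximates a given power of $\zeta-z_1$ at $z_1$, vanishes to high order at $z_3$, and has its remaining poles at $z_2$. The same holds with the first and third points exchanged. Since $x_1$ and $x_3$ are nonzero, Lemma \ref{lem:simple} gives $B=0$.
\end{proof}

\subsection{The main theorems for vertex operator algebras}

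\begin{proof}[Proof of Main Theorem \ref{mthm:voa}]
We have shown that $V$ is simple, self-contragredient and of CFT type, and that (3) holds. Proposition \ref{prop:fusion} with $i=0$ shows that the $W_j$ are inequivalent. So
\[
X\longmapsto W(X)=\bigoplus_i\Hom(X_i,X)\otimes W_i
\]
is an equivalence from $\cC$ onto $\cV$, and $\cV$ is closed under contragredients. Extend $f\mapsto\mathcal Y_f$ to direct sums. By Proposition \ref{prop:fusion}, the module $W(X\otimes X')$ with the intertwining operator $\mathcal Y_{\mathrm{id}}$ has the universal property of the $P(z)$-tensor product of $W(X)$ and $W(X')$ in $\cV$.

Since every intertwining operator in $\cV$ is some $\mathcal Y_f$, the identities \eqref{eq:assoc} and their analogues for longer products verify the convergence and expansion hypotheses of \cite{HLZ}. The associativity isomorphism of \cite{HLZ} is characterized by sending products to iterates. By \eqref{eq:assoc}, it is the image of the associator of $\cC$. The braiding is characterized by analytic continuation along a half turn. By (P1) and the definition of $\LL^i$, it is the image of the braiding of $\cC$. The unit isomorphisms agree by (P1). The twists agree because the weights of $W_i$ lie in $h_i+\ZZ$.
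\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:glue}]
Apply Main Theorem \ref{mthm:voa} to $\cU$ with reversed braiding and inverse twist. The first part of \cite[Main Theorem 3]{CKM} states that a braid-reversed equivalence $U_i\mapsto W_i$ between rigid semisimple vertex tensor categories, inverting the twists, makes $\bigoplus_iU_i'\otimes W_i$ a simple conformal vertex algebra extending $U\otimes V$. Its weights are integers because the twists cancel.

Take $N$ so large that all weights of $U_i'\otimes W_i$ exceed $1$ for $i\neq0$. Then $A$ has CFT type and the same weight one space as $U$. So $A$ is self-contragredient by \cite{Li}. The commutant of $U$ is $\Hom_U(U,A)=V$, and likewise the commutant of $V$ is $U$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:defect}]
The ribbon fusion category $\cZ(\cF)$ contains a simple commutative algebra with trivial twist, containing the unit object once, whose module category is $\cF$ \cite{DMNO}. Apply Main Theorem \ref{mthm:voa} to $\cZ(\cF)$. By \cite{HKL}, the image $A$ of this algebra in $\cV$ is a simple vertex operator algebra extension of $V$. It has CFT type by part (3) of the theorem.
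\end{proof}

\end{document}
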